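\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\N}{\mathbb N}\newcommand{\HH}{\mathbb H}
\newcommand{\cL}{\mathcal L}\newcommand{\cH}{\mathcal H}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\Cas}{\operatorname{Cas}}

\title[Manifolds isospectral on all forms]{K\"ahler and homogeneous manifolds isospectral on all forms and not homeomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58J53; Secondary 53C55, 53C30}

\begin{document}

\begin{abstract}
We show that the spectra of the Hodge-Laplacian in all degrees do not determine the topology of a simply connected manifold, even when the metric is K\"ahler or homogeneous. We give a formula for the heat trace on forms of certain fibre bundles and deduce a criterion for isospectrality. With it we construct arbitrarily large families of simply connected projective manifolds, with K\"ahler metrics, which are isospectral on $(p,q)$-forms for all $p,q$ and have pairwise non-isomorphic rational cohomology rings. We also construct arbitrarily large families of simply connected compact homogeneous manifolds which are isospectral on $p$-forms for all $p$ and pairwise non-homeomorphic. Finally, allowing disconnected manifolds, we give isospectral closed manifolds with different Euler characteristics.
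\end{abstract}

\maketitle

\section{Introduction}

In \cite{MR}, Miatello and Rossetti used flat manifolds to show that agreement of the $p$-form spectra for some values of $p$ leaves much of the topology free. In their examples the Betti numbers, the orientability or the existence of a K\"ahler structure may differ. The present article deals with the strongest hypothesis of this kind, namely $p$-isospectrality (isospectrality on $p$-forms) for \emph{every} $p$.

Under this hypothesis the Betti numbers agree, and one can tell whether the metric is Einstein or has constant curvature (see \cite{Pa}). Non-homeomorphic examples are nevertheless known. They include those given by Sunada's method (\cite{Su}), the flat manifolds with different cohomology rings in \cite{LMR1}, and the lens spaces in \cite{LMR2}. In all of these the two manifolds are quotients of one Riemannian manifold, so the difference comes from the covering groups. We ask whether the spectra determine the topology when there is no fundamental group, and we show that they do not, even in two very restricted classes of metrics. We construct:

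\smallskip
-- Arbitrarily large families of simply connected projective manifolds, with K\"ahler metrics, which are isospectral on $(p,q)$-forms for all $p,q$ and have pairwise non-isomorphic rational cohomology rings. In particular no two are homotopy equivalent (Theorem 5.2).

-- Arbitrarily large families of simply connected compact homogeneous Riemannian manifolds which are $p$-isospectral for all $p$ and pairwise non-homeomorphic (Theorem 5.3).

-- For each $p_0\ge0$, two closed manifolds which are $p$-isospectral for $0\le p\le p_0$ and have different Euler characteristics (Theorem 6.1). Unlike the previous ones, these manifolds are not connected.
\smallskip

The manifolds in the first two items are bundles over a product $Y_1\times\dots\times Y_K$ of K\"ahler manifolds. Their heat trace on forms is a multilinear function of certain spectral data of the $Y_b$ (Theorem 3.1). We choose the fibre so that even permutations of the $Y_b$ give isometric bundles. If the spectral data are linearly dependent, the alternating part of the multilinear function vanishes, and then odd permutations preserve the spectra too. Linear dependences are found among products of Grassmannians by counting generators (Section 4).

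The first simply connected isospectral manifolds were given by Schueth (see \cite{Sch}), who also showed that her explicit examples are not $1$-isospectral. Sutton (\cite{St}) gave homogeneous examples. The result closest to ours is that of An, Yu and Yu (\cite{AYY}), who found simply connected homogeneous spaces which are isospectral \emph{on functions} and not homeomorphic. In the opposite direction, Liu and Xu (\cite{LX}) have recently shown that the spectrum on functions determines $\C P^n$ among K\"ahler manifolds. We know of no earlier example of non-homeomorphic simply connected manifolds which are $p$-isospectral for all $p$.

Two of the ideas we use are borrowed. The comparison of even and odd permutations through a vanishing determinant is due to Larsen and Pink (\cite{LP}), who applied it to dimension data of subgroups. The decomposition of a Laplacian by the weights of a torus underlies the method of Gordon and Schueth (see \cite{Go}, \cite{Sch}).

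\section{Preliminaries}

By a \emph{polarized manifold} we mean a compact connected K\"ahler manifold $(Y,\omega)$ together with a Hermitian holomorphic line bundle $L$ whose Chern curvature is $-i\omega$. A product of polarized manifolds is polarized by the exterior tensor product of the line bundles.

Let $n=\dim_\C Y$ and $m\in\Z$. We set $E_m(Y)=\bigoplus_{p,q}\Omega^{p,q}(Y,L^m)$. On this space we have the covariant exterior derivative $D=D'+D''$, the operator $\cL=\omega\wedge\cdot$, its adjoint $\Lambda$, and the operators $P,Q$ which multiply a $(p,q)$-form by $p$ and by $q$. Let $\Delta,\Delta',\Delta''$ be the Laplacians of $D,D',D''$. We recall the Bochner--Kodaira--Nakano identities (see \cite[Ch.~VI, VII]{De}), written with graded commutators:
\begin{equation}\label{BKN}
\begin{gathered}
D'^2=D''^2=0,\qquad [D',D'']=-im\cL,\qquad [\cL,D']=[\cL,D'']=0,\\
[\Lambda,D']=iD''^*,\qquad [\Lambda,D'']=-iD'^*,\qquad [\cL,\Lambda]=P+Q-n,\\
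[D',D''^*]=0,\qquad \Delta=\Delta'+\Delta'',\qquad \Delta''=\Delta'+m(P+Q-n).
\end{gathered}
\end{equation}
We attach to $Y$ the function
\[
h_Y(m,t,z,w)=\sum_{p,q}z^pw^q\,\tr\big(e^{-t\Delta}\,\big|\,\Omega^{p,q}(Y,L^m)\big),\qquad m\in\Z,\quad t,z,w>0 .
\]
Separation of variables gives $h_{Y\times Y'}=h_Yh_{Y'}$.

By a \emph{module} we mean a finite dimensional subspace of $E_m(Y)$ which is stable under $P,Q,D',D'',\cL$ and their adjoints. Two modules are \emph{equivalent} if there is a unitary map between them which intertwines these operators.

\begin{proposition}\label{mod}
The $L^2$-completion of $E_m(Y)$ is an orthogonal sum of irreducible modules, in which each equivalence class $\pi$ has a finite multiplicity $\mu_Y(m,\pi)$. If $Y_1,\dots,Y_k$ have the same dimension and $\sum_b a_bh_{Y_b}=0$ for some constants $a_b$, then
\[
\sum_b a_b\,\mu_{Y_b}(m,\pi)=0\qquad\text{for all } m,\pi .
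\]
\end{proposition}

\begin{proof}
Consider the self-adjoint elliptic operator
\[
C=\Delta''-mP=\Delta'+m(Q-n).
\]
The first expression shows that $C$ commutes with $D''$, and the second that it commutes with $D'$. It also commutes with $P$, $Q$ and $\cL$. For $\cL$ this follows from $[D',D'']=-im\cL$ if $m\ne0$, and it is classical if $m=0$. Hence the eigenspaces of $C$ are modules. Since our set of operators is closed under adjoints, they are orthogonal sums of irreducible ones.

By \eqref{BKN}, the span of $1,C,P,Q$, the raising operators $D',D'',\cL$ and the lowering operators $D'^*,D''^*,\Lambda$ is closed under graded commutators. Its structure constants depend only on $n$ and $m$. Take an irreducible module on which $C=c$, and in it a unit vector $v$ of pure type $(p,q)$ with $p+q$ minimal. The lowering operators kill $v$. Thus the module is spanned by the vectors obtained from $v$ by raising operators. The inner products of these vectors are computed by moving lowering operators to the right, so they depend only on $n,m,c,p,q$.

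Therefore, for fixed $n$ and $m$, the class of the module is determined by $(c,p,q)$. Moreover, the trace of $z^Pw^Q$ on it is $z^pw^q$ plus terms of higher total degree. So for each $c$ there are finitely many classes, and their traces are linearly independent.

Finally, $\Delta=2C+m(P-Q+n)$. Hence the hypothesis implies, for each $m$ and $c$, that $\sum_ba_b\tr\big(z^Pw^Q\,|\,\ker(C-c)\cap E_m(Y_b)\big)=0$. The assertion follows by linear independence.
\end{proof}

\section{The spectrum on forms of a fibre bundle}

Let $F$ be a closed connected Riemannian manifold with an isometric action of the torus $T^K$, generated by the Killing fields $V_1,\dots,V_K$. Let $f_1,\dots,f_K$ be positive smooth invariant functions on $F$. Given polarized manifolds $(Y_b,\omega_b,L_b)$, $1\le b\le K$, all of complex dimension $n$, let $S_b$ be the unit circle bundle of $L_b$, and set
\[
M=M(Y_1,\dots,Y_K)=(S_1\times\dots\times S_K)\times_{T^K}F .
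\]
This is a bundle over $Y_1\times\dots\times Y_K$ with fibre $F$, and the Chern connections define a horizontal distribution on it. We give $M$ the metric in which horizontal and vertical spaces are orthogonal, the fibres carry the metric of $F$, and the horizontal spaces carry $\sum_bf_b\,g_{Y_b}$.

We say that we are in the \emph{complex case} if $F$ is a Hermitian manifold and $T^K$ acts holomorphically. Then the horizontal and vertical complex structures define a bidegree on the forms on $M$. We use this bidegree only when $M$ is K\"ahler, so that the Hodge-Laplacian $\Delta_M$ preserves it, and we make this part of the definition of the complex case. We then put
\[
Z(Y_1,\dots,Y_K)=\sum_{p,q}z^pw^q\,\tr\big(e^{-t\Delta_M}\,\big|\,\Omega^{p,q}(M)\big).
\]
In general we use the same notation with $z=w$ and the total degree.

A permutation $\sigma$ of $\{1,\dots,K\}$ will be called a \emph{symmetry} if there is an isometry $\gamma$ of $F$, holomorphic in the complex case, such that $\gamma_*V_b=V_{\sigma(b)}$ and $f_{\sigma(b)}\circ\gamma=f_b$ for all $b$. In this case $M(Y_{\sigma(1)},\dots,Y_{\sigma(K)})$ is isometric to $M(Y_1,\dots,Y_K)$, holomorphically in the complex case.

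\begin{theorem}\label{crit}
There are non-negative functions $\zeta_{m,\pi}(t,z,w)$, depending only on $n$, on $F$ with its action, and on the $f_b$, such that
\begin{equation}\label{multi}
Z(Y_1,\dots,Y_K)=\sum_{m\in\Z^K}\ \sum_{\pi=(\pi_1,\dots,\pi_K)}\zeta_{m,\pi}\,\prod_{b=1}^K\mu_{Y_b}(m_b,\pi_b).
\end{equation}

Let $I\subset\{1,\dots,K\}$. Suppose that every even permutation of $I$ is a symmetry and that the functions $h_{Y_b}$, $b\in I$, are linearly dependent. Then all the manifolds obtained from $M$ by permuting the $Y_b$, $b\in I$, are $p$-isospectral for all $p$. In the complex case they are isospectral on $(p,q)$-forms for all $p,q$.
\end{theorem}

\begin{proof}
By means of the horizontal distribution we identify forms on $M$ with $T^K$-invariant horizontal forms on $\prod S_b$ having values in $\Omega(F)$. Decompose $\Omega(F)$ into weight spaces. The space of $L^2$-forms on $M$ is then the completed orthogonal sum of the spaces
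\[
E_{m_1}(Y_1)\otimes\dots\otimes E_{m_K}(Y_K)\otimes\Omega(F)_m,\qquad m\in\Z^K,
\]
where $\Omega(F)_m$ is the weight space which is paired with $\bigotimes L_b^{m_b}$.

Let $\alpha=\alpha_1\otimes\dots\otimes\alpha_K$, with each $\alpha_b$ of pure degree, and let $\beta\in\Omega(F)_m$. The curvature of the horizontal distribution is, up to sign, $\sum_b\omega_bV_b$. So the decomposition of $d$ into its horizontal, vertical and curvature parts reads
\begin{equation}\label{d}
d(\alpha\otimes\beta)=\sum_bD_b\alpha\otimes\beta+(-1)^{\deg\alpha}\Big(\alpha\otimes d\beta\pm\sum_b\cL_b\alpha\otimes\iota_{V_b}\beta\Big).
\end{equation}
Here $D_b,\cL_b$ act on the $b$-th factor of the graded tensor product, and the sign $\pm$ depends only on conventions. By the definition of the metric,
\begin{equation}\label{norm}
\|\alpha\otimes\beta\|^2=\prod_b\|\alpha_b\|^2\cdot\int_F|\beta|^2\prod_bf_b^{\,n-\deg\alpha_b}.
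\end{equation}

Decompose each $E_{m_b}(Y_b)$ as in Proposition \ref{mod}. For irreducible summands $W_b$, put $\cH=W_1\otimes\dots\otimes W_K\otimes\Omega(F)_m$. These spaces are mutually orthogonal and their sum is dense. The orthogonal projection onto $\cH$ is the tensor product of the projections onto its factors. It preserves smooth forms and the degree (the bidegree, in the complex case), and it commutes with $d$ by \eqref{d}. Being self-adjoint, it commutes with $d^*$ and $\Delta_M$.

By \eqref{d} and \eqref{norm}, the graded space $\cH$, with its inner product and its differential, depends on the $Y_b$ only through $n$, $m$ and the classes $\pi_b$ of the $W_b$. Hence so does its contribution $\zeta_{m,\pi}$ to $Z$. This proves \eqref{multi}.

For the second assertion we may assume that $I=\{1,\dots,k\}$. For $\sigma\in S_k$ let $Z_\sigma=Z(Y_{\sigma(1)},\dots,Y_{\sigma(k)},Y_{k+1},\dots,Y_K)$. The series \eqref{multi} converges and has non-negative terms, so
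\[
\sum_{\sigma\in S_k}\operatorname{sgn}(\sigma)Z_\sigma=\sum_{m,\pi}\zeta_{m,\pi}\,\det\big(\mu_{Y_b}(m_i,\pi_i)\big)_{1\le b,i\le k}\,\prod_{b>k}\mu_{Y_b}(m_b,\pi_b).
\]
By Proposition \ref{mod}, every determinant on the right vanishes. On the other hand, $Z_\sigma$ depends only on $\operatorname{sgn}(\sigma)$, because even permutations are symmetries. Hence the two values of $Z_\sigma$ coincide.
\end{proof}

\section{Linear relations among products of Grassmannians}

For $1\le a\le b$ let $G(a,b)=U(a+b)/(U(a)\times U(b))$, of complex dimension $ab$. We polarize it by the Pl\"ucker bundle $L=\mathcal O(1)$ with its invariant Hermitian metric. A projective line then has area $2\pi$. This means that, for all $a$ and $b$, the K\"ahler metric is the one induced by the form $-\tr(XY)$ on $\mathfrak u(a+b)$.

\begin{proposition}\label{gen}
For each $N\ge2$, the functions $h_{G(a,b)}$ with $a+b\le N$ lie in a $\Q$-algebra of functions of $(m,t,z,w)$ which is generated by $4N+3$ elements.
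\end{proposition}

\begin{proof}
Put $e=a+b$, $H=U(a)\times U(b)$ and $\theta=e^{-t}$ (this is the only place in the proof where $e$ is not $a+b$). The bundle $L$ is associated to the determinant of $U(a)$ or to its inverse, according to conventions. We assume the former; the other choice only changes $m$ into $-m$.

We first express $\Delta$ through the Casimir operator. On a homogeneous bundle over a symmetric space, $\nabla^*\nabla=\Cas_{U(e)}-\Cas_H$, where $\Cas_H$ acts on the fibre. On $\Lambda^{p,q}\otimes L^m$ we have
\[
\Cas_H=\Cas_H|_{\Lambda^{p,q}}+am^2\pm2m(p-q).
\]
In the Weitzenb\"ock formula for $\Delta$, the Riemannian curvature contributes $\Cas_H|_{\Lambda^{p,q}}$, and the curvature $-im\omega$ of $L^m$ contributes $\pm m(p-q)$. Hence
\[
\Delta=\Cas_{U(e)}-am^2+\kappa\,m(p-q)
\]
for a constant $\kappa$ which does not depend on $a,b$. Set $z'=z\theta^{\kappa m}$ and $w'=w\theta^{-\kappa m}$. By Frobenius reciprocity, $h_{G(a,b)}=\sum z'^pw'^q\,T_{p,q}$, where
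\[
T_{p,q}=\theta^{-am^2}\sum_\lambda\dim V_\lambda\cdot\dim\operatorname{Hom}_H(V_\lambda,\Lambda^{p,q}\otimes\textstyle\det^m)\cdot\theta^{\Cas(\lambda)}
\]
and $V_\lambda$ runs over the irreducible representations of $U(e)$.

Let $x_1,\dots,x_a,y_1,\dots,y_b$ be the coordinates on the diagonal torus and let $\mathrm V$ denote the Vandermonde product. Let $\delta=(e-1,\dots,1,0)$, and let $A_{\lambda+\delta}$ be the alternating sum of the monomial with exponent $\lambda+\delta$. By Weyl's character and integration formulas, the dimension of the space of homomorphisms above is the constant term of
\begin{equation}\label{CT}
A_{\lambda+\delta}\cdot(x_1\cdots x_a)^{-m}\cdot B(x,y)\cdot\frac{\mathrm V(x)\mathrm V(y)}{\prod_{i,j}(x_i-y_j)} ,
\end{equation}
where $B$ is a Laurent polynomial with rational coefficients, independent of $\lambda$ and $m$. We have used that $\mathrm V(x^{-1})\mathrm V(y^{-1})$ equals $\mathrm V(x)\mathrm V(y)$ up to a sign and a monomial.

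By the Cauchy--Vandermonde identity, the last factor in \eqref{CT} is, up to sign, the determinant of the $b\times b$ matrix with rows $\big((x_i-y_j)^{-1}\big)_j$, $1\le i\le a$, and $(y_j^l)_j$, $0\le l<b-a$. Expand the determinant, and expand each $(x_i-y_j)^{-1}$ in the region $|y_j|<|x_i|$. It follows that the constant term of \eqref{CT} is a finite rational combination, with coefficients independent of $\lambda$ and $m$, of sums
\[
\sum_{j\in\N_0^a}\big(\text{coefficient of }(x,y)^{\eta(j)}\text{ in }A_{\lambda+\delta}\big),
\]
where
\[
\eta(j)=\nu+\sum_{i=1}^a\big((m+j_i)\varepsilon_i-j_i\,\varepsilon_{a+\tau(i)}\big).
\]
Here $\nu\in\Z^e$, the map $\tau:\{1,\dots,a\}\to\{1,\dots,b\}$ is injective, and $\varepsilon_1,\dots,\varepsilon_e$ is the canonical basis.

Now $\dim V_\lambda=\mathrm V(\lambda+\delta)/\mathrm V(\delta)$ and $\Cas(\lambda)=c(\lambda+\delta)-c(\delta)$, with $c(\eta)=\sum_i\eta_i(\eta_i-e+1)$. Since $\mathrm V$ is alternating and $c$ is symmetric, summation over $\lambda$ shows that $T_{p,q}$ is a finite rational combination of the absolutely convergent series
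\begin{equation}\label{ser}
\sum_{j\in\N_0^a}\mathrm V(\eta(j))\,\theta^{\,c(\eta(j))-c(\delta)-am^2}.
\end{equation}
The factor $\mathrm V(\eta(j))$ is an integral polynomial in $m,j_1,\dots,j_a$. Its degree in each $j_i$ is at most $2e-3$, because $j_i$ occurs in only two coordinates of $\eta(j)$. Since $\tau$ is injective, the exponent in \eqref{ser} has the form
\[
l+l'm+\sum_{i=1}^a\big(2j_i^2+2j_i(m+l_i)\big),\qquad l,l',l_i\in\Z .
\]
Thus \eqref{ser} is a polynomial in $m,\theta^{\pm1},\theta^{\pm m}$ and the series
\[
\psi_{r,l}=\sum_{j\ge0}j^r\,\theta^{\,2j^2+2j(m+l)},\qquad 0\le r\le2N-3,\quad l\in\Z .
\]

Finally, a shift of the summation index gives
\[
\theta^{2(m+l+1)}\psi_{r,l+2}=\sum_{i=0}^r\binom ri(-1)^{r-i}\psi_{i,l}-(-1)^r .
\]
This system is triangular, so it can be used in both directions, and the values $l=0,1$ suffice. The required algebra is therefore generated by $z',w',m,\theta^{\pm1},\theta^{\pm m}$ and $4N-4$ of the series $\psi_{r,l}$.
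\end{proof}

\begin{corollary}\label{dep}
There exist a finite set $\mathcal G$ of Grassmannians of pairwise different dimensions, an integer $k\ge3$, and products $X_1,\dots,X_k$ of members of $\mathcal G$, with repetitions allowed, such that:
\begin{enumerate}
\item[(i)] the $X_i$ have the same dimension;
\item[(ii)] no two of them have the same factors, counted with multiplicity;
\item[(iii)] $h_{X_1},\dots,h_{X_k}$ are linearly dependent.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\mathcal G$ consist of the $G(a,b)$ with $a<b\le N/2$ both prime. Their dimensions $ab$ are distinct. By Chebyshev's estimate, $|\mathcal G|$ grows like $N^2/\log^2N$, so we can fix $N$ with $|\mathcal G|>4N+4$.

Let $v$ be a new variable. By Proposition \ref{gen}, the functions $v^{\dim G}h_G$, $G\in\mathcal G$, are polynomials in $4N+4$ fixed functions. Hence they satisfy a non-zero polynomial relation over $\Q$. Since $h$ is multiplicative, the coefficient of a suitable power of $v$ in this relation is a non-trivial linear relation among the functions $h_X$ of distinct products $X$ of one dimension.

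To ensure that $k\ge3$, take two members $G_1,G_2$ of $\mathcal G$, of dimensions $d_1,d_2$, and multiply all these products by $G_1^{2d_2}$. There are at least three distinct products of the new dimension, since $G_1^{2d_2}$, $G_1^{d_2}\times G_2^{d_1}$ and $G_2^{2d_1}$ have the same dimension. We may add any of them to the list without affecting (iii).
\end{proof}

\section{Non-homeomorphic manifolds isospectral on all forms}

We fix $X_1,\dots,X_k$ as in Corollary \ref{dep} and an integer $s\ge1$. Let $K=ks$, and divide $\{1,\dots,K\}$ into $s$ \emph{blocks} of $k$ consecutive integers. Let $\Sigma\simeq(A_k)^s$ be the group of permutations which preserve each block and are even on it, and let $R=|\Sigma|$. Fix an even integer $r$ greater than the complex dimension of every member of $\mathcal G$, and put $D_0=rR$.

For $\epsilon\in\{0,1\}^s$ we define a list $Y_1,\dots,Y_K$ of polarized manifolds. In the $i$-th block we place
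\[
X_1\times\C P^{D_0},\quad X_2\times\C P^{D_0},\quad\dots,\quad X_k\times\C P^{D_0}
\]
in this order if $\epsilon_i=0$, and with the first two interchanged if $\epsilon_i=1$. By multiplicativity, the functions $h_{Y_b}$ in each block are linearly dependent. On $Y_\epsilon=Y_1\times\dots\times Y_K$ we consider the line bundles
\[
L_\sigma=\bigotimes_{b=1}^KL_b^{\sigma(b)},\qquad \ell_\sigma=c_1(L_\sigma),\qquad\sigma\in\Sigma .
\]

We first show that the classes $\ell_\sigma$ remember $\epsilon$. Write $Y_\epsilon$ as a product of Grassmannians and copies of $\C P^{D_0}$, indexed by $j$. Let $d_j$ be the complex dimension of the $j$-th factor, $y_j$ its hyperplane class, and $b(j)$ the index of the $Y_b$ to which it belongs. The $y_j$ form a basis of $H^2(Y_\epsilon,\Z)$, and
\[
\ell_\sigma=\sum_j\sigma(b(j))\,y_j .
\]
The subalgebra of $H^*(Y_\epsilon,\Q)$ generated in degree two is $A_\epsilon=\Q[y_j]/(y_j^{d_j+1})$. Primes will refer to a second element $\epsilon'\in\{0,1\}^s$.

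\begin{lemma}\label{rigid}
Let $\varphi:A_\epsilon\to A_{\epsilon'}$ be an isomorphism of graded algebras.
\begin{enumerate}
\item[(a)] There are a bijection $\rho$ and non-zero rational numbers $t_j$ such that $\varphi(y_j)=t_jy'_{\rho(j)}$ and $d'_{\rho(j)}=d_j$.
\item[(b)] If $\varphi\big(\sum_\sigma\ell_\sigma^{\,ir}\big)=\sum_\sigma(\ell'_\sigma)^{ir}$ for $1\le i\le R$, then $\epsilon=\epsilon'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The largest exponent for which a power of $\sum c_jy_j$ is non-zero equals $\sum_{c_j\ne0}d_j$. The classes for which this number is not maximal form the union of the coordinate hyperplanes. Hence $\varphi$ takes coordinate hyperplanes to coordinate hyperplanes. It therefore takes coordinate lines to coordinate lines, and it preserves the $d_j$.

(b) Let $u_1,\dots,u_K$ be the hyperplane classes of the factors $\C P^{D_0}$ of $Y_{\epsilon'}$, and let $U$ be the span of the remaining $y'_j$. In polynomial degrees at most $D_0$, the algebra $A_{\epsilon'}/(U)^2$ coincides with $\Q[u_1,\dots,u_K]\otimes(\Q\oplus U)$, where $U^2=0$. The latter is contained in the local ring $B=\Q(u_1,\dots,u_K)\otimes(\Q\oplus U)$. Since $rR=D_0$, the hypothesis and Newton's identities give
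\[
\prod_{\sigma\in\Sigma}\big(T-\varphi(\ell_\sigma)^r\big)=\prod_{\sigma\in\Sigma}\big(T-(\ell'_\sigma)^r\big)\qquad\text{in }B[T].
\]
The residues $\big(\sum_b\sigma(b)u_b\big)^r$ of the roots on the right are non-zero and pairwise distinct. So there is a bijection $\sigma\mapsto\sigma'$ of $\Sigma$ such that $\varphi(\ell_\sigma)^r$ and $(\ell'_{\sigma'})^r$ have the same residue. On substituting $T=\varphi(\ell_\sigma)^r$, all the other factors on the right become units. Hence $\varphi(\ell_\sigma)^r=(\ell'_{\sigma'})^r$ in $B$. The only roots of unity in $B$ are $\pm1$, so $\varphi(\ell_\sigma)=\pm\ell'_{\sigma'}$. Comparing coefficients, we get
\[
|t_j|\,\sigma(b(j))=\sigma'\big(b'(\rho(j))\big)\qquad\text{for all } j \text{ and all }\sigma\in\Sigma .
\]

Since $k\ge3$, the group $\Sigma$ is transitive on each block. Letting $\sigma$ vary, we see that multiplication by $|t_j|$ carries a set of $k$ consecutive integers onto another such set. Thus $|t_j|=1$. Taking $\sigma=1$, we obtain $\tau\in\Sigma$ with $b(j)=\tau(b'(\rho(j)))$ for all $j$.

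Hence $\rho$ matches the factors of $Y_{\tau(b)}$ with those of $Y'_b$, preserving dimensions. A factor is determined by its dimension, so $Y'_b=Y_{\tau(b)}$ for all $b$. By Corollary \ref{dep}(ii), the manifolds in one block are distinct. Therefore $\tau$ is a transposition on any block with $\epsilon_i\ne\epsilon'_i$. As $\tau$ is even on every block, $\epsilon=\epsilon'$.
\end{proof}

We now fix an integer $\nu>\dim_\C Y_\epsilon$. Let $M_\epsilon$ be the bundle of lines in the vector bundle
\[
\mathcal V=\mathcal O^{\oplus\nu}\oplus\bigoplus_{\sigma\in\Sigma}\big(L_\sigma\oplus L_\sigma^{-1}\big)\longrightarrow Y_\epsilon .
\]

\begin{theorem}\label{kahler}
The $2^s$ manifolds $M_\epsilon$ are simply connected and projective. They carry K\"ahler metrics which are mutually isospectral on $(p,q)$-forms for all $p,q$, hence $p$-isospectral for all $p$. Their rational cohomology rings are pairwise non-isomorphic.
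\end{theorem}

\begin{proof}
The first assertion is clear, since $Y_\epsilon$ is simply connected and projective.

Let $e=\nu+2R$ be the rank of $\mathcal V$. Then $M_\epsilon=M(Y_1,\dots,Y_K)$ with $F=\C P^{e-1}$. The torus acts on the homogeneous coordinate $z_\alpha$ by a weight $(a_{\alpha1},\dots,a_{\alpha K})$, which is either $0$ or $\pm(\sigma(1),\dots,\sigma(K))$ with $\sigma\in\Sigma$. Let $\Theta$ be the curvature of the dual of the tautological line bundle on $M_\epsilon$, with the metric induced from $\mathcal V$. Consider the closed $(1,1)$-form
\[
\Omega=i\Theta+(K+1)\sum_b\omega_b .
\]
By the usual formula for $\Theta$ (see \cite[Ch.~V]{De}), $\Omega$ has no mixed horizontal-vertical part and restricts to the Fubini--Study form on the fibres. Its horizontal part is $\sum_bf_b\omega_b$, where
\[
f_b=K+1-\frac{\sum_\alpha a_{\alpha b}|z_\alpha|^2}{\sum_\alpha|z_\alpha|^2}\ \ge\ 1 .
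\]
So $\Omega$ defines a K\"ahler metric of the type considered in Section 3, for any ordering of the $Y_b$. Each element of $\Sigma$ permutes the set of weights. It is therefore a symmetry, realized by a permutation of the coordinates $z_\alpha$. Applying Theorem \ref{crit} to one block at a time, we obtain the isospectrality.

By the projective bundle formula, the subalgebra of $H^*(M_\epsilon,\Q)$ generated in degree two is
\[
A_\epsilon[\xi]/(\Pi_\epsilon),\qquad \Pi_\epsilon(\xi)=\xi^\nu\prod_\sigma(\xi^2-\ell_\sigma^2).
\]
It is free over $A_\epsilon$, with basis $1,\xi,\dots,\xi^{e-1}$. Since $e-1>\dim_\C Y_\epsilon$, a class $\eta$ of degree two lies in $A_\epsilon$ if and only if $\eta^{e-1}=0$.

Let $\varphi:H^*(M_\epsilon,\Q)\to H^*(M_{\epsilon'},\Q)$ be a graded isomorphism. By the above, it takes $A_\epsilon$ onto $A_{\epsilon'}$, and $\varphi(\xi)=c\xi'+\eta$ with $c\ne0$ and $\eta\in A_{\epsilon'}$. After multiplying $\varphi$ by $c^{-i}$ in degree $2i$, we may assume that $c=1$. Then
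\[
(\xi'+\eta)^\nu\prod_\sigma\big((\xi'+\eta)^2-\varphi(\ell_\sigma)^2\big)
\]
is a monic polynomial of degree $e$ in $\xi'$ which vanishes in cohomology, so it equals $\Pi_{\epsilon'}(\xi')$. The coefficient of $\xi'^{\,e-1}$ gives $\eta=0$. The remaining coefficients show that $\varphi$ takes every symmetric polynomial in the $\ell_\sigma^2$ to the same polynomial in the $\ell_\sigma'^{\,2}$. By Lemma \ref{rigid}(b), $\epsilon=\epsilon'$.
\end{proof}

The same line bundles give homogeneous examples. Let $N_\epsilon$ be the fibre product over $Y_\epsilon$ of the unit sphere bundles of $L_\sigma^{\oplus\nu}$, $\sigma\in\Sigma$. Thus $N_\epsilon=M(Y_1,\dots,Y_K)$ with $F=(S^{2\nu-1})^R$, where $T^K$ acts on the factor indexed by $\sigma$ by scalars, with weight $(\sigma(1),\dots,\sigma(K))$. We take unit round spheres and $f_b=1$ for all $b$.

\begin{theorem}\label{homog}
The $2^s$ manifolds $N_\epsilon$ are simply connected compact homogeneous Riemannian manifolds. They are mutually $p$-isospectral for all $p$ and pairwise non-homeomorphic.
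\end{theorem}

\begin{proof}
The base and the fibre are simply connected, hence so is $N_\epsilon$. A product of unitary groups acts transitively on $Y_\epsilon$, and the action lifts to the $S_b$, preserving the connections. The group $U(\nu)^R$ acts transitively on $F$ and commutes with $T^K$. Together these two groups act transitively on $N_\epsilon$ by isometries. The elements of $\Sigma$ are symmetries, realized by permutations of the factors of $F$. So the isospectrality follows again from Theorem \ref{crit}.

The fibre is $(2\nu-2)$-connected and $2\nu-2\ge\dim_\R Y_\epsilon$. Hence $H^2(N_\epsilon,\Z)=H^2(Y_\epsilon,\Z)$, and the subalgebra of $H^*(N_\epsilon,\Q)$ generated in degree two is $A_\epsilon$. The tangent bundle of $N_\epsilon$ is stably isomorphic to the pull-back of $TY_\epsilon\oplus\bigoplus_\sigma L_\sigma^{\oplus\nu}$. For $i\ge1$ the number $ir$ is even and exceeds the complex dimension of every member of $\mathcal G$. Therefore
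\[
\operatorname{ch}_{ir}(TN_\epsilon\otimes\C)=\frac2{(ir)!}\Big((D_0+1)\sum_{b=1}^Ku_b^{\,ir}+\nu\sum_{\sigma\in\Sigma}\ell_\sigma^{\,ir}\Big),
\]
where $u_b$ is the hyperplane class of the factor $\C P^{D_0}$ of $Y_b$.

These classes are universal polynomials in the rational Pontryagin classes, which are invariant under homeomorphisms by Novikov's theorem (\cite{No}). So a homeomorphism between $N_{\epsilon'}$ and $N_\epsilon$ induces an isomorphism $\varphi:A_\epsilon\to A_{\epsilon'}$ which preserves them. Since $\varphi$ preserves the integral lattices in degree two, Lemma \ref{rigid}(a) shows that it takes the $u_b$ to the $u'_b$ up to order and signs. It thus preserves $\sum_bu_b^{\,ir}$, and consequently $\sum_\sigma\ell_\sigma^{\,ir}$. By Lemma \ref{rigid}(b), $\epsilon=\epsilon'$.
\end{proof}

\section{The Euler characteristic}

The spectrum on functions of a closed surface determines its Euler characteristic (see \cite{MS}), whether or not the surface is connected. Linear relations similar to those of Section 4 show that this fails in general. For earlier uses of such relations, see \cite{DR} for flat orbifolds and \cite{AYY} for dimension data.

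\begin{theorem}\label{euler}
For each $p_0\ge0$ there are two closed manifolds of dimension $138(p_0+1)$ which are $p$-isospectral for $0\le p\le p_0$ and have different Euler characteristics. Each is a finite disjoint union of products of compact rank one symmetric spaces.
\end{theorem}

\begin{proof}
We normalize the maximum of the sectional curvature to be $1$, and write $Z_0(X)$ for the heat trace on functions. For the spaces below, the eigenvalues are $x^2-x_0^2$ with $x\in x_0+\N_0$, and the multiplicities are as follows (see \cite{CW}).
\[
\begin{array}{c|c|c}
X&x_0&\text{multiplicity}\\ \hline
S^{2n}&n-\frac12&\frac{2x}{(2n-1)!}\prod_{i=1}^{n-1}\big(x^2-(i-\frac12)^2\big)\\[3pt]
\C P^3&\frac32&\frac x6(x^2-\frac14)^2\\[3pt]
\HH P^2&\frac52&\frac x{360}(x^2-\frac14)^2(x^2-\frac94)\\[3pt]
\C P^5&\frac52&\frac x{1440}(x^2-\frac14)^2(x^2-\frac94)^2
\end{array}
\]
Each polynomial vanishes at the points of $\frac12+\N_0$ below $x_0$. Expanding the last three in terms of those of the spheres, and putting $u=e^{-2t}$, we get
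\begin{equation}\label{three}
\begin{aligned}
Z_0(\C P^3)&=Z_0(S^4)+10u^2Z_0(S^6),\\
Z_0(\HH P^2)&=Z_0(S^6)+7u^3Z_0(S^8),\\
Z_0(\C P^5)&=Z_0(S^6)+28u^3Z_0(S^8)+126u^7Z_0(S^{10}).
\end{aligned}
\end{equation}

Let $\mathcal R$ be the polynomial ring over $\Z$ in symbols $[X]$ for these seven spaces, graded by real dimension. Both $\chi$ and $Z_0$ (for each fixed $t$) extend to ring homomorphisms on $\mathcal R$. In $\mathcal R[u]$ set $W=[\C P^3]-10u^2[S^6]$ and
\begin{align*}
f&=\big([\HH P^2]-7u^3[S^8]\big)[S^4]-[S^6]\,W,\\
g&=\big([\C P^5]-126u^7[S^{10}]\big)[S^4]^2-28u^3[S^8][S^4]\,W-[S^6]\,W^2 .
\end{align*}
These polynomials have degrees $3$ and $7$ in $u$, and their coefficients are homogeneous of dimensions $12$ and $18$. So their resultant $\Phi\in\mathcal R$ is homogeneous of dimension $7\cdot12+3\cdot18=138$.

By \eqref{three}, $u=e^{-2t}$ is a common root of $Z_0(f)$ and $Z_0(g)$. Hence $Z_0(\Phi)=0$ for all $t$. On the other hand,
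\begin{align*}
\chi(f)&=-2\,(14u^3-20u^2+1),\\
\chi(g)&=-8\,(126u^7-280u^5+100u^4+56u^3-40u^2+1).
\end{align*}
Modulo $5$ the two parentheses become $1-u^3$ and $u^7+u^3+1$, without change of degree. A common root would satisfy $u^3=1$ and $u=-2$, which is impossible in characteristic $5$. Thus $\chi(\Phi)\ne0$.

By the K\"unneth formula, $X\mapsto\sum_pz^p\tr(e^{-t\Delta}\,|\,\Omega^p(X))$ also extends to a ring homomorphism on $\mathcal R$. Its value on $\Phi$ is divisible by $z$, so its value on $\Phi^{p_0+1}$ is divisible by $z^{p_0+1}$. Write $\Phi^{p_0+1}$ as a difference of two homogeneous polynomials with non-negative coefficients. Reading sums as disjoint unions and monomials as Riemannian products, we obtain the required manifolds.
\end{proof}

\begin{remark}
The manifolds of Section 5 have very large dimension, since Corollary \ref{dep} rests on a counting argument. We do not know the least dimension in which Theorem \ref{kahler} or Theorem \ref{homog} has an analogue, nor whether the metrics can be taken to be Einstein.

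We have not been able to make the manifolds in Theorem \ref{euler} connected. Theorem \ref{crit} does turn a linear relation into a connected isospectral pair, but the Euler characteristic of $M(Y_1,\dots,Y_K)$ equals $\chi(F)\prod_b\chi(Y_b)$ and so does not depend on the order of the $Y_b$. To our knowledge, it is an open question whether connected closed manifolds which are isospectral on functions must have the same Euler characteristic.
\end{remark}

\end{document}
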